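# Critical exponents and universality for finite-range oriented percolation in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct periodic, finite-range dependent oriented percolation models on the square lattice whose scaling limits are scaling limits of critical oriented Bernoulli percolation. For these models we prove two predictions of the renormalization group.

- Critical exponents exist. The probability of surviving to height $n$ is $n^{-\delta+o(1)}$, and the associated width is $n^{\zeta+o(1)}$.
- Universality holds in finite codimension. After any small finite-range change in the law of the variables defining the model, tuning a fixed finite number of parameters restores the exponents and the scaling limits.

Consequently, either the exponents of the Bernoulli model exist, or universality fails among finite-range models. The main step is to show that the box-crossing property makes the linearized renormalization group compact. Existence of the exponents for the Bernoulli model itself remains open.

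## 1 Introduction

### 1.1 Motivation

Let $\mathbb L=\{(x,t)\in\mathbb Z^2: x+t\text{ even}\}$, with edges oriented from $(x,t)$ to $(x\pm1,t+1)$. Let $\mathbb P$ denote critical Bernoulli percolation on these edges. Write $A\to B$ if an open oriented path leads from $A$ to $B$. Set $\ell_n=\mathbb R\times\{n\}$ and $\theta_n=\mathbb P(0\to\ell_n)$.

Duminil-Copin, Tassion and Teixeira [DTT18] proved a box-crossing property for $\mathbb P$, for boxes of height $n$ and a suitable width $w_n$. They deduced polynomial bounds on $\theta_n$ and $w_n$, and pointed to the scaling limit and the exponents as the main open question. Two things are predicted. First,
$$\theta_n=n^{-\delta+o(1)},\qquad w_n=n^{\zeta+o(1)},\tag{1.1}$$
with $\delta\approx0.1595$ and $\zeta\approx0.6326$ [Jen99]. Second, these exponents and the scaling limit do not depend on the details of the model [Jan81, Gra82]. In Wilson's explanation of universality [WK74], all but finitely many perturbations become invisible at large scales.

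Since [DTT18], Sakai [Sak18] has proved hyperscaling, and Spece [Spe26] has shown that $w_n\ge cn^{1/2+\varepsilon}$. Neither result gives the existence of an exponent or compares two models. For short-range percolation, the known theorems of those two kinds rely on a mean-field limit or on exact identities, as in [Smi01, OAI26]. Here the behavior is not mean-field and no exact solution is known. To our knowledge, exponents had not been shown to exist for any finite-range model in this class.

### 1.2 Main results

A *test* is a triple $T=(A,B,h)$. Here $h\ge1$ is an integer, $A$ is a finite union of intervals $[p,p+1]$ with $p\in\mathbb Z$, and $B$ is either such a union or $\mathbb R$. Put
$$\mathcal E_T(a,b)=\{aA\times\{0\}\to aB\times\{hb\}\}.$$
In Section 1.3 we fix a geometric sequence $b_l$ and widths $a_l\asymp w_{b_l}$. A *Bernoulli scaling limit* is a pointwise limit of the functions $T\mapsto\mathbb P(\mathcal E_T(a_l,b_l))$ along a subsequence of $l$.

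**Theorem 1.1 (existence of exponents).** *There exist $\delta>0$, $\zeta\in(0,1)$ and a periodic, finite-range dependent law $\mathbf Q$ on the edge configurations of $\mathbb L$ with the following properties.*

1. *If $I$ is one period of $\ell_0$, then $\mathbf Q(I\to\ell_n)=n^{-\delta+o(1)}$.*
2. *The least $x\ge0$ such that $\mathbf Q([0,x]\times\{0\}\to\ell_n)\ge\frac12$ is $n^{\zeta+o(1)}$.*
3. *There are a geometric sequence $\hat b_j$, widths $\hat a_j=\hat b_j^{\,\zeta+o(1)}$, Bernoulli scaling limits $\Phi_j$ and $\rho<1$ such that, for every test $T$,*
$$\big|\mathbf Q(\mathcal E_T(\hat a_j,\hat b_j))-\Phi_j(T)\big|\le C_T\rho^j .$$

The third item places $\mathbf Q$ in the class of the Bernoulli model. It excludes solvable examples such as the voter model.

To state the second result we describe the models. Divide the plane into equal rectangular cells indexed by $\mathbb Z^2$. The *color* of a cell is its index modulo $4\mathbb Z^2$. A *library* consists of $m$ edge configurations of a cell, called tiles, for each of the 16 colors. A labeling $\sigma\in\{1,\dots,m\}^{\mathbb Z^2}$ then defines an edge configuration of $\mathbb L$. Our tiles will be samples of $\mathbb P$.

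A *polymer* is a finite nonempty set of cells that is connected, diagonal neighbors included. An *interaction* is a $4\mathbb Z^2$-periodic family $G=(G_X)$ indexed by polymers. Each $G_X$ is a function of the labels in $X$ with mean zero under the uniform product law $\mathbf U$, and $G_X=0$ when $|X|$ is large. For a constant $\Lambda\ge2$ fixed later, set
$$|||G|||=\sup_v\sum_{X\ni v}\Lambda^{|X|}\|G_X\|_\infty,\qquad \mathbf Q_G[f]=\sum_{\mathcal F}\mathbf U\Big[f\prod_{X\in\mathcal F}G_X\Big],$$
where $\mathcal F$ runs over finite families of disjoint polymers. If $|||G|||\le1$, then $\mathbf Q_G$ is a finite-range dependent probability measure (Section 4.1). The terms with $|X|=1$ change the frequencies of the tiles, and the others correlate nearby tiles.

**Theorem 1.2 (universality).** *There exist a library, interactions $G_1,\dots,G_k$ and $\varepsilon>0$ such that the following holds. For every interaction $G$ with $|||G|||\le\varepsilon$, there are real numbers $c_1,\dots,c_k$ for which $\mathbf Q_{G+c_1G_1+\dots+c_kG_k}$ satisfies Theorem 1.1. The data $\delta,\zeta,\hat a_j,\hat b_j,\Phi_j$ do not depend on $G$. The numbers $c_1,\dots,c_k$ are analytic along every finite-dimensional linear family of interactions $G$.*

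The range of $G$ is arbitrary, and $k$ does not depend on it. The construction also has a consequence for the Bernoulli model.

**Corollary 1.3.** *Either the exponents (1.1) exist for Bernoulli percolation, or there are two finite-range models that satisfy Theorem 1.1 with different exponents.*

These results rest on the following property of $\mathbb P$, which says that a box acts on distant connections through boundedly many numbers, up to a small error. The *pattern* of a region records which of its boundary vertices are connected to which inside it.

**Theorem 1.4 (compactness).** *For every $\eta>0$ there is $d$ such that the following holds for all $l$. Let $Q$ be an $a_l\times b_l$ cell, and let $Q'$ be the concentric box five times larger. On functions $f$ of the edges of $Q$, the operator $f\mapsto\mathbb E[f\mid\text{pattern of }Q']$ is within $\eta$, in $L^1\to L^1$ norm, of an operator of rank at most $d$.*

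**Strategy and earlier ideas.** We define an exact renormalization map on local perturbations of $\mathbb P$, using polymer coordinates in the manner of Brydges and Yau [BY90]. Theorem 1.4 makes its derivative compact. The proof of that theorem is a quantitative form of an argument of Dunford and Pettis [DP40].

We do not know that the renormalization has a fixed point. We use instead an ergodic measure on its limit points, as Furstenberg does for fractals [Fur08]. A typical orbit then has exponents and, as in Ruelle's work [Rue82], a stable manifold of finite codimension. Finally, we show that this manifold contains finite models. Finite approximations of percolation appear in the work of Langlands and Lafortune [LL94] and of Schramm and Smirnov [SS11].

**Limitations and open problems.** We do not prove (1.1) for $\mathbb P$, nor that the sequence $\Phi_j$ converges. The library and the integer $k$ are not explicit. Theorem 1.2 covers changes in the law of the tiles, but not the addition of arbitrary new tiles. Removing any of these restrictions would be of interest.

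### 1.3 Preliminaries

**Inputs.** We use the FKG and BK inequalities [Gri99]. Let $H(m,n)$ and $V(m,n)$ be the probabilities of crossing $[0,m]\times[0,n]$ horizontally (in a given direction) and vertically. For large $n$, [DTT18, Theorem 1.3 and Remark 2.5] give
$$H(3w_n,n),\ V(w_n,3n)\ge c,\qquad H(w_n,\Delta n),\ V(\Delta w_n,n)\le1-c(\Delta).\tag{1.2}$$
The proof of [DTT18, Proposition 4.1] gives
$$\mathbb P\big(0\to\{(x,n):|x|\ge kw_n\}\big)\le Ce^{-ck}\theta_n .\tag{1.3}$$
Let $R_n$ be the rightmost point of $\ell_n$ reached from the left half of $\ell_0$. Section 4 of that paper also shows that $w_n\asymp\mathbb ER_n^+$, that $\mathbb ER_{2n}^+\le(2-c)\mathbb ER_n^+$, and that $w_{rn}\ge3w_n$ for large $r$.

Fix a large power of two $L$. Put $b_l=L^{l+1}$, and let $a_l$ be the power of two in $[w_{b_l},2w_{b_l})$. By the facts just quoted, we may choose $L$ so that
$$128\le a_{l+1}/a_l\le L/2 .\tag{1.4}$$

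**Further notation.** The *cells of level $l$* are the rectangles $[pa_l,(p+1)a_l]\times[qb_l,(q+1)b_l]$. Each edge lies in exactly one of them. We identify a set $X$ of cells with its union, and write $X^+$ for the set of cells equal or adjacent to a cell of $X$.

The *annulus of a cell $v$ is crossed* if an open path in $v^+$ joins $v$ and $\partial v^+$, in either direction. By (1.2) and FKG,
$$\mathbb P(\text{the annulus of }v\text{ is crossed})\le1-c_0 .\tag{1.5}$$
Let $Q$ and $W$ be concentric lattice translates of cells of levels $j<q$. Using disjoint annuli, we get
$$\mathbb P(\text{an open path joins }Q\text{ and }\partial W)\le C(1-c_0)^{q-j}.\tag{1.6}$$
Constants never depend on the level.

**Organization of the paper.** Section 2 defines the renormalization map and proves Theorem 1.4. Section 3 constructs the stable manifold, and Section 4 finds tile models on it. Section 5 returns to connection probabilities and proves the main theorems.

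## 2 The renormalization map

### 2.1 Patterns and cuts

A *geometry* is either the plane, or a strip $\mathbb R\times[0,n]$ together with a bounded set $A\subset\ell_0$ and a set $B\subset\ell_n$. In the second case, paths are required to stay in the strip.

The *terminals* of a finite set $X$ of cells are the vertices of $\partial X$ and, in a strip, the two sets $A$ and $B$. The pattern $[X]$ lists the ordered pairs of terminals joined by an open path in $X$.

If $X\subset U$, the edges of $X$ affect $[U]$ and $\{A\to B\}$ only through $[X]$. In particular, for a function $f$ of the edges of $X$,
$$\mathbb E\big[f\,\big|\,[U]\big]=\mathbb E\big[\,\mathbb E[f\mid[X]]\,\big|\,[U]\big].\tag{2.1}$$

**Lemma 2.1.** *There is a set of vertices $S_X$, determined by the edges of $X^+\setminus X$, that meets every open path in $X^+\setminus X$ joining $X$ and $\partial X^+$ in either direction. It satisfies*
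$$\mathbb P(|S_X|>2k|X|)\le|X|(1-c_0)^k .$$
*In every geometry, once the edges of $X^+\setminus X$ are fixed, $[X^+]$ takes at most $2^{(|S_X|+2)^2}$ values.*

*Proof.* Take the union of a minimum vertex cut for each direction, chosen by a translation-invariant rule. If $|S_X|>2k|X|$, Menger's theorem gives more than $k|X|$ disjoint paths. Then the annulus of some cell of $X$ has $k$ disjoint crossings, and we apply BK and (1.5).

Consider a path between terminals of $X^+$ that uses an edge of $X$. If it starts on $\partial X^+$, it meets $S_X$ no later than its first visit to $X$. If it ends on $\partial X^+$, it meets $S_X$ no earlier than its last visit to $X$. So $[X^+]$ is determined by the edges of $X^+\setminus X$ together with the connections in $X^+$ among the vertices of $S_X$ and the sets $A,B$. ∎

**Lemma 2.2.** *For all $\eta>0$ and $n$ there is $d$ such that, whenever $|X|\le n$, the operator $f\mapsto\mathbb E[f\mid[X^{++}]]$ on functions of the edges of $X$ is within $\eta$, in $L^1\to L^1$ norm, of an operator of rank at most $d$.*

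Theorem 1.4 is the case $n=1$.

*Proof.* Identify $f$ with the signed measure $f\,\mathbb P$. The operator is then the composition of two Markov kernels: $k_1$, from the configuration of $X$ to $[X^+]$, and $k_2$, from $[X^+]$ to $[X^{++}]$.

Call a configuration of $X^+\setminus X$ good if it allows at most $N$ values of $[X^+]$. By Lemma 2.1 we can choose $N=N(\eta,n)$ so that this has probability at least $1-\eta/3$. Let $k_1'$ be the part of $k_1$ coming from good configurations. Then $\|k_1-k_1'\|\le\eta/3$, and
$$k_1'(x,y)\le m_1(y):=\mathbb P(\text{the configuration is good and allows }y),\qquad\sum_ym_1(y)\le N .$$
Define $k_2'$ and $m_2$ in the same way, increasing $N$ if necessary.

The kernel $k_1'$ sends a measure of total variation one to a density bounded by one with respect to $m_1$. This density has norm at most $\sqrt N$ in $L^2(m_1)$. Next, $k_2'$ acts from $L^2(m_1)$ to $L^2(m_2)$ with an integral kernel bounded by one, so its Hilbert–Schmidt norm is at most $N$. It is therefore within $N/\sqrt d$ of an operator of rank $d$. Finally, the inclusion $L^2(m_2)\subset L^1(m_2)$ has norm at most $\sqrt N$. The total error is at most $2\eta/3+N^2/\sqrt d$. ∎

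### 2.2 Activities

Set $\Gamma=512$. An *activity* of level $l$ is a family $K=(K_X)$ indexed by the polymers of level $l$. Each $K_X$ is a complex function of the edges of $X$ with $\mathbb EK_X=0$, and we require
$$\|K\|:=\sup_v\sum_{X\ni v}\Gamma^{|X|}\|K_X\|_1<\infty .$$
A *family* always means a finite family $\mathcal F$ of polymers with no cell in common. Put $K_{\mathcal F}=\prod_{X\in\mathcal F}K_X$. In a strip, define
$$\langle K\rangle=\sum_{\mathcal F}\mathbb E\big[1_{A\to B}\,K_{\mathcal F}\big].$$
The event depends on finitely many cells, and a term vanishes unless each of its polymers contains one of them. So the series converges absolutely.

For a polymer $X$, take the cells of level $l+1$ that contain a cell of $X$, and add their neighbors. Call the result $\bar X$. A walk of fewer than $2|X|$ steps covers $X$, and any 128 consecutive steps stay in a $2\times2$ block of level $l+1$. Hence
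$$|\bar X|\le16+|X|/4 .\tag{2.2}$$
The same walks show that at most $64^n$ polymers of size $n$ contain a given cell.

Let $\bar{\mathcal F}=\bigcup_{X\in\mathcal F}\bar X$. A nonempty family is a *cluster* if it is connected for the relation "$\bar X$ and $\bar X'$ share a cell". The renormalization map and its linear part are
$$(\mathcal RK)_U=\sum_{\mathcal F\text{ cluster},\ \bar{\mathcal F}=U}\mathbb E\big[K_{\mathcal F}\mid[U]\big],\qquad(\mathcal AK)_U=\sum_{\bar X=U}\mathbb E\big[K_X\mid[U]\big].$$
Both depend on the geometry and raise the level by one. Every family splits uniquely into clusters whose sets $U$ are disjoint. Since $\{A\to B\}$ sees each $U$ only through $[U]$, grouping terms gives
$$\langle\mathcal RK\rangle=\langle K\rangle .\tag{2.3}$$

For weights $z(X)\ge0$, put
$$s(z)=C_1\sup_v\sum_{X\ni v}\Gamma^{|X|/2}z(X),\qquad C_1=L^2\Gamma^{32}.$$

**Lemma 2.3.** *If $s=s(z)\le1$, then for every cell $u$ of level $l+1$ and every $n\ge1$,*
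$$\sum_{U\ni u,\ |U|=n}\Gamma^n\sum_{\mathcal F\ne\emptyset,\ \bar{\mathcal F}=U}\ \prod_{X\in\mathcal F}z(X)\le s\,2^{-n},$$
*where $U$ runs over polymers. If a polymer $X_0$ is fixed and the constraint is replaced by $\bar X_0\cup\bar{\mathcal F}=U$, the bound holds with an extra factor $\Gamma^{2|\bar X_0|}$.*

*Proof.* By (2.2), $\sum_{X\subset U}\Gamma^{2|\bar X|}z(X)\le sn$. Since $n\le\sum_{X\in\mathcal F}|\bar X|$, the inner sum is at most $\Gamma^{-2n}(e^{sn}-1)\le s\,\Gamma^{-2n}e^n$. Now use $64e/\Gamma\le\frac12$. The second claim is proved in the same way. ∎

For $\epsilon\le1$, call $K$ *$\epsilon$-tame* if there are weights with $s(z)\le\epsilon$ such that
$$\big\|\mathbb E[K_{\mathcal F}\mid[U]]\big\|_1\le\prod_{X\in\mathcal F}z(X)\qquad\text{whenever }U\supset\bar{\mathcal F}.$$
By Lemma 2.3, in this case
$$\text{the part of }\mathcal RK\text{ on polymers of size }n\text{ has norm at most }\epsilon2^{-n}.\tag{2.4}$$
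Every $K$ with $\|K\|\le1/C_1$ is $C_1\|K\|$-tame. So $\mathcal R$ is a uniform limit of polynomials on this ball. It is holomorphic and bounded by one there, and Cauchy's estimate gives $\|\mathcal RK-\mathcal AK\|\le C\|K\|^2$.

Let $\mathcal X_l$ be the Banach space of translation-invariant activities of level $l$. In the plane geometry we obtain maps $\mathcal R_l$ and $\mathcal A_l$ from (a ball of) $\mathcal X_l$ to $\mathcal X_{l+1}$.

**Proposition 2.4.** *There are $d$ and $C$ such that, for every $l$, we can write $\mathcal A_l=E_l+\iota_l\beta_l$. Here $\|E_l\|\le\frac1{16}$, and the operators $\beta_l:\mathcal X_l\to\mathbb C^d$ and $\iota_l:\mathbb C^d\to\mathcal X_{l+1}$ are real and have norm at most $C$.*

*Proof.* By Lemma 2.3, polymers of size larger than $n$ contribute an operator of norm at most $C_1\Gamma^{-n/2}$. Up to translations of level $l+1$, the number of remaining polymers is bounded uniformly in $l$. For each of them, the map $K_X\mapsto\mathbb E[K_X\mid[\bar X]]$ factors through the operator of Lemma 2.2, by (2.1). Replace that operator by its approximation, with the mean subtracted. This gives an operator of bounded rank and bounded norm within $\frac1{16}$ of $\mathcal A_l$. Factor it using an Auerbach basis of its range. ∎

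## 3 The stable manifold

### 3.1 Choice of scales

The operators $\mathcal A_l$ act on different spaces, so we first transport them to $\mathcal H=\ell^2(\mathbb N;\mathbb C^d)$. Define
$$\Pi_lx=\big(8^p\,\beta_{l+p}E_{l+p-1}\cdots E_l\,x\big)_{p\ge0}.$$
The $p$-th coordinate is at most $C2^{-p}\|x\|$. Hence the operators $\gamma_l=\Pi_{l+1}\iota_l$ stay in a compact set of operators from $\mathbb C^d$ to $\mathcal H$. A direct computation gives
$$\Pi_{l+1}\mathcal A_l=M(\gamma_l)\,\Pi_l,\qquad\text{where }M(\gamma)y=\tfrac18(y_{p+1})_{p\ge0}+\gamma y_0 .\tag{3.1}$$

Write $\vartheta_l=\theta_{b_l}$ and
$$\xi_l=\Big(\gamma_l,\ \log_L\frac{a_{l+1}}{a_l},\ \log_L\frac{\vartheta_l}{\vartheta_{l+1}}\Big).$$
These triples stay in a compact set, by (1.4) and by Lemma 5.1 below, whose proof uses only Section 1.3. Let $\Sigma$ be the set of two-sided sequences of the form $(\lim_i\xi_{l_i+j})_{j\in\mathbb Z}$ with $l_i\to\infty$. It is compact, and the shift is a homeomorphism of it.

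Fix **any** ergodic shift-invariant probability measure $\mu$ on $\Sigma$. Let $\zeta$ and $\delta$ be the $\mu$-means of the second and third entries. By (1.4) and Lemma 5.1, $\zeta\in(0,1)$ and $\delta>0$.

We use the multiplicative ergodic theorem for quasi-compact cocycles [Rue82, FLQ13], in the form of a tempered dichotomy [BD19, Proposition 3.2]. It reads as follows.

> *Consider a continuous cocycle of operators on a separable Hilbert space, over a homeomorphism of a compact metric space with an ergodic measure. Suppose that each operator is the sum of a compact operator and one of norm at most $\kappa$. Let $\lambda>\kappa$ lie outside a certain countable set. For almost every point, the operators $M_j$ along its orbit admit projections $P_j$ of constant finite rank such that $M_jP_j=P_{j+1}M_j$ and $M_j$ is a bijection between their ranges. Moreover, for all $j,q\ge0$,*
> $$\|M_{j,q}(1-P_q)\|\le C(\tfrac32)^q\lambda^{j-q}\ \ (j\ge q),\qquad\|M_{j,q}P_q\|\le C(\tfrac32)^q\lambda^{j-q}\ \ (j\le q).\tag{3.2}$$
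> *Here $M_{j,q}=M_{j-1}\cdots M_q$ for $j\ge q$. For $j<q$, it is the inverse of $M_{q,j}$ between the ranges of the projections.*

Apply this to $M(\gamma)$, with $\kappa=\frac18$ and some $\lambda\in(\frac14,\frac12)$. Fix a point of $\Sigma$ at which (3.2) holds and at which the Birkhoff averages of the last two entries converge to $\zeta$ and $\delta$. Fix levels $l_i\to\infty$ that produce this point, and a nonprincipal ultrafilter on the indices $i$. From now on, $\lim_i$ and "for most $i$" refer to this ultrafilter.

Let $\mathbf X_j$ be the ultraproduct of the spaces $\mathcal X_{l_i+j}$. Its elements are bounded sequences $(K^i)$, with norm $\lim_i\|K^i\|$, modulo those of norm zero. Since our bounds are uniform, the maps above induce maps $\mathbf R_j$, $\mathbf A_j$ and $\boldsymbol\Pi_j:\mathbf X_j\to\mathcal H$ with the same properties. In particular $\boldsymbol\Pi_{j+1}\mathbf A_j=M_j\boldsymbol\Pi_j$.

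Only bounded perturbations can be added to a probability density with either sign. We therefore call an element of $\mathbf X_j$ *simple* if it has a representative in which the polymer sizes and the norms $\|K^i_X\|_\infty$ are bounded uniformly in $i$. Let $\mathbf Y_j$ be the closure of the space of simple elements. By (2.4), $\mathbf R_j$ maps a ball of $\mathbf Y_j$ into $\mathbf Y_{j+1}$. Hence $\mathbf A_j\mathbf Y_j\subset\mathbf Y_{j+1}$ as well.

The spaces $F_j=P_j\boldsymbol\Pi_j\mathbf Y_j$ have bounded dimension, and $M_j$ maps $F_j$ injectively into $F_{j+1}$. So their dimension is eventually equal to a constant $k$. After adding a constant to all the $l_i$, we may assume that $M_jF_j=F_{j+1}$ for all $j\ge0$.

Choose real simple elements $e_1,\dots,e_k\in\mathbf Y_0$ whose images under $P_0\boldsymbol\Pi_0$ form a basis of $F_0$. Write $c\cdot e=\sum_\alpha c_\alpha e_\alpha$.

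### 3.2 Tuning the parameters

**Proposition 3.1.** *There is $r_0>0$ such that the following holds for $r\le r_0$. Let $\psi$ be a holomorphic map from $\{c\in\mathbb C^k:|c|<r\}$ to $\mathbf Y_1$, real for real $c$, such that*
$$\|\psi(c)-\mathbf R_0(c\cdot e)\|\le r^2 .$$
*Then there is a real $c$ with $|c|<r$ such that*
$$\|\mathbf R_{j-1}\circ\cdots\circ\mathbf R_1(\psi(c))\|\le r2^{-j}\qquad\text{for all }j\ge1 .$$
*If $\psi$ depends holomorphically on further parameters, so does $c$.*

*Proof.* We first solve the linear problem. Let $g_q\in\mathbf Y_q$, $q\ge1$, satisfy $\|g_q\|\le\lambda^{2q}$. Define $c$ by
$$P_0\boldsymbol\Pi_0(c\cdot e)=-\sum_{q\ge1}M_{0,q}P_q\boldsymbol\Pi_qg_q .$$
The series converges by (3.2), and its terms lie in $F_0$. So $c$ exists and $|c|\le C$.

Put $x_0=c\cdot e$ and $x_{j+1}=\mathbf A_jx_j+g_{j+1}$. With the convention $g_0=x_0$,
$$\boldsymbol\Pi_jx_j=\sum_{q=0}^jM_{j,q}(1-P_q)\boldsymbol\Pi_qg_q-\sum_{q>j}M_{j,q}P_q\boldsymbol\Pi_qg_q .$$
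By (3.2), $\|\boldsymbol\Pi_jx_j\|\le C\lambda^j$. The zeroth coordinate of $\Pi_l$ is $\beta_l$, so Proposition 2.4 gives $\|x_{j+1}\|\le\frac1{16}\|x_j\|+C\lambda^j$. Hence $\|x_j\|\le C\lambda^j$.

Now consider the Banach space of pairs $(c,(x_j)_{j\ge1})$ with $x_j\in\mathbf Y_j$, normed by $\max(|c|,\sup_j\lambda^{-j}\|x_j\|)$. To a pair of norm less than $r$, associate the solution of the linear problem with
$$g_1=\psi(c)-\mathbf A_0(c\cdot e),\qquad g_{j+1}=\mathbf R_j(x_j)-\mathbf A_jx_j .$$
This map is holomorphic. Since $\|g_q\|\le Cr^2\lambda^{2q}$, its values have norm at most $Cr^2\le r/8$ when $r$ is small. By Cauchy's estimate, it is a contraction of the closed ball of radius $r/2$.

Its fixed point is real, and satisfies $x_1=\psi(c)$ and $x_{j+1}=\mathbf R_j(x_j)$. As a uniform limit of iterates, it is holomorphic in any further parameters. ∎

## 4 Tile models

### 4.1 The measures $\mathbf Q_G$

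Let $G$ be real with $|||G|||\le1$. For a finite set $V$ of cells, let $Z_V$ be the sum of $G_{\mathcal F}$ over the families contained in $V$. Then
$$Z_V=Z_{V\setminus v}+\sum_{v\in X\subset V}G_XZ_{V\setminus X}.$$
By induction on $|V|$, we have $Z_V\ge\frac12Z_{V\setminus v}>0$, as in [Dob96]. Indeed, the induction hypothesis gives $0<Z_{V\setminus X}\le2^{|X|-1}Z_{V\setminus v}$.

For a local function $f$, a family contributes to $\mathbf Q_G[f]$ only if each of its polymers meets the support of $f$. So $\mathbf Q_G[f]=\mathbf U[fZ_V]$ for large $V$, and $\mathbf Q_G$ is a probability measure. For the same reason, expectations factorize when the supports are far enough apart.

### 4.2 Sampling a library

Let $\epsilon_0\in(0,1)$ be the constant of Proposition 5.3, whose proof does not use the present section. Fix $t\in(0,1)$ with $4tC_1\Gamma\le\epsilon_0$. Set $\Lambda=\Gamma t^{-9}$ and $\epsilon_1=\epsilon_0/(2C_1)$.

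Consider a library of level $l_i$, and write $\mathbf Q^i_G$ for the corresponding law on edges. Let $h_v$ be the density with respect to $\mathbb P$ of a uniform tile in the cell $v$, and put $h_X=\prod_{v\in X}h_v$. Let $\hat G_X$ be the density of the image of the signed measure $G_X\mathbf U$ on the configurations of $X$. Define the activity
$$K^i(G)_X=\hat G_X+(h_X-1)1_{|X|=1}.$$
Writing $h_v=1+(h_v-1)$ on the cells not covered by polymers of $G$, we get
$$\mathbf Q^i_G(A\to B)=\langle K^i(G)\rangle .\tag{4.1}$$
This activity is not small, but it will become small after one renormalization step. It is $4\mathbb Z^2$-periodic, so in the plane $\mathcal RK^i(G)$ is translation invariant.

Call a geometry *admissible* if it is the plane, or if $A$ and $B$ are unions of horizontal sides of cells of level $l_i$. An *environment* of a cell $v$ is obtained by drawing each of its eight neighbors independently, either from the library or from $\mathbb P$. There are $2^8$ kinds of environment.

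Given an environment, let $p$ and $\hat p$ be the laws of $[v^+]$ when $v$ is drawn from $\mathbb P$ and from the library, respectively. Write $\mathsf E$ for the average over the environment. We impose the following conditions, for every color, every kind of environment and every admissible geometry. Up to translation, they involve a bounded number of cases.

- **(a)** $|S_{\{v\}}|\le k_0$ whenever all eight neighbors of $v$ are tiles.
- **(b)** $\mathsf E\|\hat p-p\|_1\le t^{16}$.
- **(c)** $\mathsf E\,\hat p(\{y:p(y)<\eta_q\})\le2^{-q}$ for all $q\ge1$.

The constants $k_0$ and $\eta_q>0$ will not depend on $i$.

**Lemma 4.1.** *If (b) holds and $G$ is a complex interaction with $|||G|||\le\epsilon_1$, then $K^i(G)$ is $\epsilon_0$-tame in every admissible geometry.*

*Proof.* Expand $K^i(G)_{\mathcal F}$ into terms $\prod_{v\in D}(h_v-1)\prod_{X\in\mathcal F'}\hat G_X$, and put $n=\sum_{X\in\mathcal F'}|X|$.

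Discard the cells of $D$ adjacent to a polymer of $\mathcal F'$. Among the rest, keep those of the most frequent color. This leaves a set $D'$ with $16|D'|\ge|D|-9n$. The blocks $v^+$, $v\in D'$, are disjoint from each other and from the polymers of $\mathcal F'$.

Before conditioning on $[U]$, we may replace the factors in each such block by their conditional expectation given $[v^+]$. Since $|h_u-1|\le h_u+1$, condition (b) bounds the $L^1$ norm of the result by $2^{|D\cap v^+|}t^{16}$. Also $\|\hat G_X\|_1\le\|G_X\|_\infty$. So the conditional expectation of the whole term has norm at most
$$2^{|D|}\,t^{|D|-9n}\prod_{X\in\mathcal F'}\|G_X\|_\infty .$$
We may therefore take $z(X)=2t\,1_{|X|=1}+t^{-9|X|}\|G_X\|_\infty$, for which $s(z)\le\epsilon_0$. ∎

Let $(e^i_\alpha)$ be a real bounded representative of $e_\alpha$. Define an interaction $G^i_\alpha$ by evaluating $e^i_\alpha$ on tiles and subtracting the mean. Its range and norm are bounded independently of $i$, of $m$ and of the library. Fix $r\le\min(r_0,\epsilon_0/2)$ so small that $|||c\cdot G^i|||\le\epsilon_1/4$ and $C_1\|c\cdot e^i\|\le1$ whenever $|c|<r$.

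**Lemma 4.2.** *If $m$ is large, there are $k_0$, $(\eta_q)$ and, for every $i$, a library satisfying (a), (b), (c) and, in the plane,*

- **(d)** $\|\mathcal RK^i(c\cdot G^i)-\mathcal R(c\cdot e^i)\|\le r^2/2$ *for all $|c|<r$.*

*Proof.* Sample the $16m$ tiles independently from $\mathbb P$. We show that each condition can be made to hold with probability as close to one as we wish, uniformly in $i$.

The nine cells of $v^+$ have distinct colors. So, after averaging over the library, an environment has law $\mathbb P$ and is independent of the tiles of $v$. Given the environment, $\hat p$ is the empirical measure of $m$ independent samples of $p$. By Lemma 2.1, $p$ has at most $N$ atoms, except with a probability $\chi(N)$ that tends to zero.

Hence the left side of (b) has mean at most $2\chi(N)+\sqrt{N/m}$. The left side of (c) has mean at most $\chi(N)+N\eta_q$, which we can make a small multiple of $4^{-q}$. Markov's inequality gives (b) and (c). Once $m$ is fixed, a union bound gives (a) for large $k_0$.

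For (d), Lemma 4.1 and (2.4) allow us to discard the polymers $U$ above a fixed size. Boundedly many terms remain. Let $F$ be a bounded function of the edges of a set $Y$ of bounded size, with $Y^+\subset U$. We claim that, in mean over the library,
$$\big\|\mathbb E[F(h_Y-1)\mid[U]]\big\|_1\longrightarrow0\quad\text{as }m\to\infty,\tag{4.2}$$
uniformly in $i$ and in $\|F\|_\infty\le1$.

To see this, fix the edges of $Y^+\setminus Y$. Outside an event of small probability, $[Y^+]$ has at most $N$ possible values $y$. For each $y$, we compare $\mathbb E[F1_{[Y^+]=y}]$, taken over the edges of $Y$, with the average of the same function over the $m^{|Y|}$ labelings of $Y$. All but a fraction $O(1/m)$ of the pairs of labelings use $2|Y|$ distinct samples. So the mean square error is $O(1/m)$, and (4.2) follows.

For $G=G^i_\alpha$ we have $\hat G_X=(e^i_{\alpha,X}-\mathbb E[e^i_{\alpha,X}h_X])\,h_X$, and the subtracted constant tends to zero by (4.2). Expand the factors $h_v-1$ and apply (4.2) again. The terms containing such a factor tend to zero. The others approach the corresponding terms of $\mathcal R(c\cdot e^i)$. ∎

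Fix such libraries. The interactions $G^i_\alpha$ lie in a bounded subset of a fixed finite-dimensional space, so we can define $G_\alpha=\lim_iG^i_\alpha$. For $|||G|||\le\epsilon_1$, let $\Psi(G)\in\mathbf X_1$ be the class of $(\mathcal RK^i(G))_i$.

**Lemma 4.3.** *We have $\Psi(G)\in\mathbf Y_1$.*

*Proof.* Let $Y^+\subset U$ and $v\in Y$, and let $\mathcal D$ be an event determined by $[U]$. By (c),
$$\mathbb E[h_Y1_{\mathcal D}]\le2^{-q}+\eta_q^{-1}\,\mathbb E[h_{Y\setminus v}1_{\mathcal D}]\qquad\text{for every }q .$$
By induction on $|Y|$, the functions $\mathbb E[h_Y\mid[U]]$ are uniformly integrable as $i$ varies. The function $(\mathcal RK^i(G))_U$ is dominated by a bounded linear combination of them. Truncating it and subtracting the mean therefore approximates it in $L^1$ by bounded functions, uniformly in $i$. Large polymers are controlled by (2.4). ∎

**Proposition 4.4.** *There is $\varepsilon>0$ such that the following holds for every real interaction $G$ with $|||G|||\le\varepsilon$. There is $c\in\mathbb R^k$, analytic in $G$, such that $G^*=G+\sum_\alpha c_\alpha G_\alpha$ satisfies $|||G^*|||\le\epsilon_1$ and, in the plane,*
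$$\lim_i\|\mathcal R^jK^i(G^*)\|\le\tfrac12\epsilon_02^{-j}\qquad\text{for all }j\ge1 .$$

*Proof.* The maps $G\mapsto\mathcal RK^i(G)$ are holomorphic and bounded by one on the ball of radius $\epsilon_1$. They are therefore $(2/\epsilon_1)$-Lipschitz on the ball of radius $\epsilon_1/2$. Take $\varepsilon<\epsilon_1r^2/4$. By (d) and Lemma 4.3, Proposition 3.1 applies to $\psi(c)=\Psi(G+\sum_\alpha c_\alpha G_\alpha)$. ∎

### 4.3 Finitely many types

Proposition 4.4 concerns a sequence of models with larger and larger cells. The next lemma shows that, for our purposes, they are a single model.

**Lemma 4.5.** *There is an index $i^*$ such that the following holds for most $i$. For every labeling $\sigma$ and all admissible $A,B$, measured in units of cells, the event $A\to B$ occurs with the library $i$ if and only if it occurs with the library $i^*$.*

*Proof.* Given $\sigma$, define the *nodes* of a cell $v$ to be its bottom side and the vertices of $S_{\{v\}}$, listed in lexicographic order. The *type* of a library is a table with one entry for each color of $v$ and each labeling of the $9\times9$ block centered at $v$. The entry records the number of nodes of each cell within distance 3 of $v$, and which of these nodes are connected to which inside the block. By (a), there are finitely many types. So one type occurs for most $i$, and we choose $i^*$ of that type.

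It suffices to show that $A\to B$ if and only if the table provides a chain of connections that starts at a side contained in $A$, passes only through vertex nodes, and ends at a side contained in $B$. Such a chain concatenates to an open path.

Conversely, take an open path starting on a side contained in $A$, say the bottom side of $v_0$. Follow it until it hits $\partial v_0^+$, and let $v_1$ be a cell of $v_0^+$ containing the hitting point. Repeat from $v_1$, and so on. The piece that starts in $v_p$ contains a vertex of $S_{\{v_p\}}$, unless it is the last piece, which stays in $v_p^+$. These vertices form the required chain. ∎

## 5 Proofs of the main theorems

### 5.1 Two estimates for Bernoulli percolation

Let $\pi(j,q)$ be the probability that some open path starting in a given cell of level $j$ moves at least $a_q/2$ horizontally or $b_q/2$ vertically.

**Lemma 5.1.** *For $j<q$,*
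$$\pi(j,q)\le C\frac{\vartheta_q}{\vartheta_j},\qquad\mathbb P\big([0,4a_j]\times\{0\}\to\ell_{b_q}\big)\asymp\frac{\vartheta_q}{\vartheta_j},\qquad c^{\,q-j}\le\frac{\vartheta_q}{\vartheta_j}\le C(1-c_0)^{q-j}.$$

*Proof.* Let $n'\ge n$ be large and even. Put $w=w_n$ and $p_n(n')=\mathbb P([w,2w]\times\{0\}\to\ell_{n'})$. We claim that
$$\theta_{n+n'}\asymp\theta_n\,p_n(n').\tag{5.1}$$
The upper bound follows from (1.3) and independence. For the lower bound, require the following paths:

- two *walls*, namely vertical crossings of $[0,w]\times[0,2n]$ and of $[2w,3w]\times[0,2n]$;
- horizontal crossings of $[0,3w]\times[0,n]$ in both directions, and a left-right crossing of $[0,3w]\times[n,2n]$;
- a path from $(2w,0)$ to $\ell_n$, and a path from $[w,2w]\times\{n\}$ to $\ell_{n+n'}$.

The pointwise median of the two walls and the path from $(2w,0)$ is an open path from $(2w,0)$ that stays between the walls. Each of the first two horizontal crossings meets it and then meets the opposite wall. So both walls are reached from $(2w,0)$ by time $n$. The last path either meets a wall, or meets the third horizontal crossing after that crossing has met the left wall. Thus $(2w,0)\to\ell_{n+n'}$, and FKG and (1.2) give (5.1).

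Taking $n'=n$ gives $\theta_{2n}\ge c\theta_n$. The second claim of the lemma follows, and together with (1.6) it gives the third.

For the first claim we may assume $q\ge j+2$. The cell $v=[0,a_j]\times[0,b_j]$ is connected to a point of $\ell_{b_j}$ at distance $ka_j$ or more from it with probability at most $Ce^{-ck}$. By independence and (5.1), $\mathbb P(v\to\ell_{b_{q-1}})\le C\vartheta_q/\vartheta_j$. Now place a wall of width $a_{q-1}$ and height $b_{q-1}$ on each side of $v$. If both walls are present, the event defining $\pi(j,q)$ implies $v\to\ell_{b_{q-1}}$. FKG concludes the proof. ∎

The second estimate shows that perturbations along the boundary of a strip contract without any tuning. An *endpoint* is an endpoint of one of the maximal intervals of $A$ or $B$.

**Lemma 5.2.** *There is an integer $N$ with the following property. Consider a strip whose height is a multiple of $b_{j+N}$, with at most four endpoints in each cell of level $j+N$. If an activity $K$ of level $j$ is supported on polymers that touch the boundary of the strip, then $\|\mathcal A^NK\|\le\frac14\|K\|$.*

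*Proof.* Let $U$ be obtained from a polymer $X$ by applying the bar $N$ times. By (2.2), $|U|\le22+|X|/4$. The operator $\mathcal A^N$ sends $K_X$ to $\mathbb E[K_X\mid[U]]$. Since $\mathbb EK_X=0$, this has norm at most $\alpha(X)\|K_X\|_1$, where $\alpha(X)$ is the probability that the edges outside $X$ do not determine $[U]$.

Let $v\in X$ touch the boundary of the strip. Let $q\le j+N$ be the largest level such that no endpoint lies within horizontal distance $a_q$ of $v$. Take $q=j$ if there is no such level above $j$. We claim that
$$\alpha(X)\le C|X|^C\min\{L^{j-q},(1-c_0)^N\}.\tag{5.2}$$

By time reversal, we may assume that $v$ touches the top line $\ell_n$. Enclose $X$ in a translate $Q$ of a cell of level $j'$, with $L^{j'-j}\le C|X|^C$. If $[U]$ is undetermined, then two terminals are connected when all edges of $X$ are open, but not when they are all closed. At least one end of the connecting path is on $\partial U$ or in $A$. So (1.6) gives the second bound in (5.2).

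For the first bound we may assume $j'\le q-3$. Let $W$ be the translate of a cell of level $q-1$ concentric with $Q$. It lies in $U$ and contains no endpoint.

Suppose the connecting path does not end in $B\cap W$. Then, after its last visit to $X$, it travels to a vertical side of $W$ within a strip of height $b_{j'}$. By (1.2) and (1.4), this has probability at most $C\exp(-ca_{q-1}/a_{j'})\le CL^{j'-q}$.

Otherwise $\ell_n\cap W\subset B$. Considering the last vertex of the path on $\partial W$ before it reaches $Q$, we see that the following event occurs.

> $\mathcal D$: when the edges of $Q$ are closed, the forward cluster in $W$ of some $y\in\partial W$ meets $Q^+$ and stays strictly below the top of $Q$.

Given the edges outside $Q^+$, the event $\mathcal D$ is decreasing. By FKG and (1.5), with probability at least $c_0\mathbb P(\mathcal D)$ it occurs and the annulus of $Q$ is not crossed. In that case the same event occurs without closing the edges of $Q$. Call this last event $\mathcal D'$.

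Fix a cell $u$ of level $q-2$. Stack at least $cL^{q-j'}$ vertical translates of $Q$ whose neighborhoods $Q^+$ lie in $u$. The corresponding translates of $W$ all contain $u^+$. If $\mathcal D'$ occurs for one of these translates, then the forward cluster in $u^+$ of some vertex of $S_{\{u\}}$ has its highest point within the range of heights of that $Q^+$. Each vertex accounts for at most four translates. Hence
$$cL^{q-j'}\,\mathbb P(\mathcal D')\le4\,\mathbb E|S_{\{u\}}|\le C,$$
which completes the proof of (5.2).

Finally, fix a cell of level $j+N$, and consider the polymers $X$ of size $n'$ whose set $U$ contains it. For each $p\in[0,N]$, the number of possible cells $v$ with $q=j+p$ is at most $Cn'a_{j+p}/a_j\le Cn'(L/2)^p$, by (1.4). Therefore
$$\|\mathcal A^NK\|\le C\|K\|\sum_{n'\ge1}(n')^C\Gamma^{-3n'/4}\ \sum_{p=0}^N2^{-p}\min\{1,L^p(1-c_0)^N\}.$$
The last sum tends to zero as $N\to\infty$. ∎

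### 5.2 From activities to connection probabilities

**Proposition 5.3.** *There are $\epsilon_0>0$ and $\rho<1$ with the following property. Let $K$ be a real activity of level $l$ that is $\epsilon_0$-tame in every admissible geometry of that level. Assume that, in the plane, $\|\mathcal R^jK\|\le\epsilon_02^{-j}$ for $1\le j\le J$.*

1. *For every test $T$, in the geometry of $\mathcal E_T(a_{l+J},b_{l+J})$, we have $|\langle K\rangle-\mathbb P(A\to B)|\le C_T\rho^J$, provided that $J\ge J_T$.*
2. *If $A=[0,4a_l]\times\{0\}$ and $B=\ell_{b_{l+J}}$, then $\langle K\rangle\asymp\vartheta_{l+J}/\vartheta_l$.*

*Proof.* Let $K_j=\mathcal R^jK$, computed in the strip under consideration.

**Step 1: the iterates decay.** On polymers contained in the interior of the strip, $K_j$ agrees with the plane iterate. On polymers that do not meet the strip, it vanishes. Lemma 5.2 applies to the remaining part. So, as long as $\|K_j\|$ is small and $j+N\le J$,
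$$\|K_{j+N}\|\le\tfrac14\|K_j\|+C\epsilon_02^{-j}+C\|K_j\|^2 .$$
We also have $\|K_1\|\le\epsilon_0$ and $\|K_{j+1}\|\le C_1\|K_j\|$. For small $\epsilon_0$ and a suitable $\rho<1$, induction gives
$$\|K_j\|\le C\epsilon_0\rho^j\qquad(1\le j\le J).\tag{5.3}$$

**Step 2: the last level.** At level $l+J$ the strip has $h$ rows, with $h=1$ in the second item. Given a family $\mathcal F$, call a vertical grid line *free* if no polymer of $\mathcal F$ has cells on both sides of it. On each side of $A$, take the nearest free line that is not reached from $A$. Let $I$ be the set of columns between these two lines.

The event $\{I=I_0,\ A\to B\}$ depends only on the edges in $I_0$. Its contribution to $\langle K_J\rangle$ therefore vanishes unless every polymer of $\mathcal F$ lies in $I_0$.

On this event, every column of $I_0$ that contains no cell of $\mathcal F$ is crossed horizontally, with at most $C_T$ exceptions. These crossings are independent of each other and of the edges of $\mathcal F$. Each has probability at most $1-c_h$, where we may assume $c_h\le\frac12$. The empty family contributes $\mathbb P(A\to B)$. Summing over the other families gives
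$$|\langle K_J\rangle-\mathbb P(A\to B)|\le C_T\sum_{I_0}(1-c_h)^{|I_0|}\big(e^{(h+2)\|K_J\||I_0|}-1\big)\le C_T\|K_J\|,$$
as soon as $\|K_J\|$ is small in terms of $h$. With (2.3) and (5.3), this proves the first item.

**Step 3: a microscopic source.** For the second item we need a relative error, so we keep track of the polymer containing $A$. A *marked activity* is a family $O=(O_X)$ of functions, not necessarily of mean zero, indexed by the polymers $X\supset A$. Set
$$\|O\|=\sum_X\Gamma^{|X|}\|O_X\|_1,\qquad\langle O,K\rangle=\sum_X\ \sum_{\mathcal F\text{ disjoint from }X}\mathbb E[1_{A\to B}\,O_XK_{\mathcal F}].$$
Let $\mathcal L_U$ be the event that $A$ is connected in $U$ to $\partial U$ or to $B$. It is determined by $[U]$ and contains $\{A\to B\}$. Define
$$(\mathcal T[K]O)_U=1_{\mathcal L_U}\sum\mathbb E\big[O_XK_{\mathcal F}\mid[U]\big],$$
where the sum is over the clusters $\{X\}\cup\mathcal F$ with $\bar X\cup\bar{\mathcal F}=U$. As in (2.3), $\langle O,K\rangle=\langle\mathcal T[K]O,\mathcal RK\rangle$.

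Define $O_1$ by the same formula, taking $X$ to be the cell $[0,a_l]\times[0,b_l]$ and $O_X=1$, but allowing $\mathcal F$ to overlap $X$. Then $\langle K\rangle=\langle O_1,K_1\rangle$. Put $O_{j+1}=\mathcal T[K_j]O_j$, and let $O^0_j$ be the same sequence for $K=0$. The second part of Lemma 2.3 gives
$$\|O_1-O_1^0\|\le C\epsilon_0,\qquad\|\mathcal T[K_j]-\mathcal T[0]\|\le C\|K_j\| .\tag{5.4}$$

From level $j$ to level $q$, with $l<j<q\le l+J$, the product of the maps $\mathcal T[0]$ sends $O_X$ to $1_{\mathcal L_U}\mathbb E[O_X\mid[U]]$, where $|U|\le22+|X|/4$. If $|X|\le L^{q-j}/2$, the event $\mathcal L_U$ forces a path outside $X$ of the kind counted by $\pi(j,q)$. The $L^1$ norm is then at most $|X|\,\pi(j,q)\|O_X\|_1$. For larger $X$, we have $\Gamma^{-|X|/2}\le C\vartheta_q/\vartheta_j$. By Lemma 5.1, the product therefore has norm at most $C\vartheta_q/\vartheta_j$.

Put $o_j=\|O_j-O^0_j\|\,\vartheta_l/\vartheta_{l+j}$. Duhamel's formula and (5.4) give
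$$o_q\le C\epsilon_0+C\sum_{1\le j<q}\|K_j\|\,(C+o_j).$$
By (5.3), $o_J\le C\epsilon_0$.

The argument of Step 2, with the marked polymer added to every family, gives $|\langle O_J,K_J\rangle-\langle O_J,0\rangle|\le C\|O_J\|\|K_J\|$. Since $\langle O^0_J,0\rangle=\mathbb P(A\to B)$, we conclude that
$$|\langle K\rangle-\mathbb P(A\to B)|\le C\epsilon_0\,\vartheta_{l+J}/\vartheta_l .$$
For small $\epsilon_0$, the second item follows from Lemma 5.1. ∎

### 5.3 Conclusion

*Proof of Theorems 1.1 and 1.2.* Take the library $i^*$ of Lemma 4.5 and the interactions $G_1,\dots,G_k$ of Section 4.2. Given $G$, let $G^*$ be as in Proposition 4.4, and put $\mathbf Q=\mathbf Q^{i^*}_{G^*}$. Define
$$\hat a_j=a_{l_{i^*}}\lim_i\frac{a_{l_i+j}}{a_{l_i}},\qquad\hat b_j=b_{l_{i^*}}L^j,\qquad\Phi_j(T)=\lim_i\mathbb P\big(\mathcal E_T(a_{l_i+j},b_{l_i+j})\big).$$
None of these depends on $G$. There are countably many tests, so each $\Phi_j$ is a Bernoulli scaling limit. By our choice of a point of $\Sigma$,
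$$\hat a_j=L^{\zeta j+o(j)},\qquad\lim_i\vartheta_{l_i+j}/\vartheta_{l_i}=L^{-\delta j+o(j)} .\tag{5.5}$$

Fix $J$. For most $i$, the following three statements hold together.

- The activity $K^i(G^*)$ satisfies the hypotheses of Proposition 5.3, by Lemma 4.1 and Proposition 4.4.
- The ratio $a_{l_i+J}/a_{l_i}$ equals its limit, since it takes finitely many values.
- The laws $\mathbf Q^i_{G^*}$ and $\mathbf Q$ give the same probability to every admissible connection event, by Lemma 4.5.

Apply (4.1) and Proposition 5.3, and take the limit in $i$. The first item of that proposition gives item 3 of Theorem 1.1, the values $J<J_T$ being absorbed in $C_T$. The second gives
$$\mathbf Q\big([0,4\hat a_0]\times\{0\}\to\ell_{\hat b_J}\big)\asymp\lim_i\vartheta_{l_i+J}/\vartheta_{l_i} .$$
With (5.5) and monotonicity in the height, this proves item 1.

By (1.2) and (1.6), there is an integer $n_0$ such that every Bernoulli scaling limit $\Phi$ satisfies
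$$\Phi([0,n_0],\mathbb R,1)\ge\tfrac34,\qquad\Phi([0,1],\mathbb R,n_0)\le\tfrac14 .$$
By item 3, for large $j$ the width in item 2 is at most $n_0\hat a_j$ at height $\hat b_j$, and at least $\hat a_j$ at height $n_0\hat b_j$. This width is monotone in the height, so (5.5) proves item 2. ∎

*Proof of Corollary 1.3.* Suppose that $-\log\theta_n/\log n$ has two limit points $\delta_-<\delta_+$. By monotonicity, they are also limit points of the Cesàro averages of the third entry of $\xi_l$. Weak limits of the empirical measures of the shifts of $(\xi_l)$ give invariant measures on $\Sigma$ with means $\delta_-$ and $\delta_+$. By ergodic decomposition, there are ergodic measures with $\delta\le\delta_-$ and with $\delta\ge\delta_+$. The measure $\mu$ in Section 3 was arbitrary, so each of them yields a model as in Theorem 1.1.

The argument for $w_n$ is the same, since (1.2) implies $w_n\asymp a_l$ for $b_l\le n\le b_{l+1}$. ∎

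## References

- [BD19] L. Backes and D. Dragičević, *Periodic approximation of exceptional Lyapunov exponents for semi-invertible operator cocycles*, Ann. Acad. Sci. Fenn. Math. 44 (2019).
- [BY90] D. Brydges and H.-T. Yau, *Grad φ perturbations of massless Gaussian fields*, Comm. Math. Phys. 129 (1990).
- [Dob96] R. L. Dobrushin, *Estimates of semi-invariants for the Ising model at low temperatures*, Amer. Math. Soc. Transl. Ser. 2, 177 (1996).
- [DP40] N. Dunford and B. J. Pettis, *Linear operations on summable functions*, Trans. Amer. Math. Soc. 47 (1940).
- [DTT18] H. Duminil-Copin, V. Tassion and A. Teixeira, *The box-crossing property for critical two-dimensional oriented percolation*, Probab. Theory Related Fields 171 (2018); arXiv:1610.10018.
- [FLQ13] G. Froyland, S. Lloyd and A. Quas, *A semi-invertible Oseledets theorem with applications to transfer operator cocycles*, Discrete Contin. Dyn. Syst. 33 (2013).
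- [Fur08] H. Furstenberg, *Ergodic fractal measures and dimension conservation*, Ergodic Theory Dynam. Systems 28 (2008).
- [Gra82] P. Grassberger, *On phase transitions in Schlögl's second model*, Z. Phys. B 47 (1982).
- [Gri99] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.
- [Jan81] H. K. Janssen, *On the nonequilibrium phase transition in reaction-diffusion systems with an absorbing stationary state*, Z. Phys. B 42 (1981).
- [Jen99] I. Jensen, *Low-density series expansions for directed percolation I*, J. Phys. A 32 (1999).
- [LL94] R. P. Langlands and M.-A. Lafortune, *Finite models for percolation*, Contemp. Math. 177 (1994).
- [OAI26] OpenAI, *Cardy's formula for critical Poisson–Voronoi percolation*, preprint (2026), github.com/openai/math.
- [Rue82] D. Ruelle, *Characteristic exponents and invariant manifolds in Hilbert space*, Ann. of Math. 115 (1982).
- [Sak18] A. Sakai, *Hyperscaling for oriented percolation in 1+1 space-time dimensions*, J. Stat. Phys. 171 (2018); arXiv:1709.08291.
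- [Smi01] S. Smirnov, *Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits*, C. R. Acad. Sci. Paris 333 (2001).
- [Spe26] M. Spece, *On the equivalence of uniform curvature and usefulness in planar first-passage percolation*, arXiv:2612.47192.
- [SS11] O. Schramm and S. Smirnov, *On the scaling limits of planar percolation*, Ann. Probab. 39 (2011).
- [WK74] K. G. Wilson and J. Kogut, *The renormalization group and the ε expansion*, Phys. Rep. 12 (1974).
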